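# Absolutely continuous spectrum for the square Fibonacci Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the square Fibonacci Hamiltonian has purely absolutely continuous spectrum for all small couplings and all phases. For arbitrary couplings, in any dimension, we locate the transition between absolutely continuous and singular spectrum for almost all phases. We also determine the type of the density of states for every choice of couplings. The mechanism is the one Leclerc used to prove Fourier decay: oscillation of the temporal distance function of the trace map.

## 1. Introduction

Let $\varphi$ be the golden ratio, and let $\Omega$ be the two-sided subshift of the substitution $\sigma:\mathsf a\mapsto\mathsf{ab},\ \mathsf b\mapsto\mathsf a$. For $\lambda>0$ and $\omega\in\Omega$ put
$$(H_{\lambda,\omega}\psi)(j)=\psi(j+1)+\psi(j-1)+\lambda\mathbf 1_{\{\omega_j=\mathsf a\}}\psi(j).$$
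This includes all potentials $\lambda\mathbf 1_{[1-1/\varphi,1)}(j/\varphi+t \bmod 1)$. "Almost every $\omega$" refers to the unique invariant measure, which is Lebesgue measure in $t$. We study
$$H^{(d)}=\sum_{i=1}^d I\otimes\dots\otimes H_{\lambda_i,\omega_i}\otimes\dots\otimes I\quad\text{on }\ell^2(\mathbb Z^d).$$
For $d=2$ this is the *square Fibonacci Hamiltonian*, a standard model of a planar quasicrystal [EL].

Let $\mu_{\lambda,\omega}$ be the sum of the spectral measures of the cyclic pair $\delta_0,\delta_{-1}$, and let $\nu_\lambda=\frac12\int\mu_{\lambda,\omega}\,d\omega$ be the density of states. Both are singular continuous. The measure $\nu_\lambda$ is exact dimensional [DGY], and we call its dimension $s_\nu(\lambda)$. The maximal spectral type of $H^{(d)}$ is $\mu_{\lambda_1,\omega_1}*\dots*\mu_{\lambda_d,\omega_d}$, and its density of states is $\nu_{\lambda_1}*\dots*\nu_{\lambda_d}$.

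**Previous results.**

- The spectrum of $H^{(2)}$ has measure zero at large coupling [DEGT] and is an interval at small coupling [DG11].
- Damanik, Gorodetski and Solomyak [DGS] proved that the density of states is absolutely continuous for *almost every* small pair $(\lambda_1,\lambda_2)$, and asked whether the exceptional set can be removed. Damanik and Gorodetski [DG18] located the transition for the density of states, again for almost every pair.
- Leclerc [L] proved power Fourier decay of $\nu_\lambda$ for small $\lambda$.
- Algom, Rodriguez Hertz and Wang [ARW] recently obtained absolute continuity of convolutions and projections of self-conformal measures from $L^1$ Littlewood–Paley estimates. See also [P].

None of this decides the spectral type at small coupling. To my knowledge, no absolutely continuous spectrum had been established for any $H^{(d)}$ with positive couplings.

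**Theorem 1.**
(a) There is $\lambda_0>0$ such that $H^{(2)}$ has purely absolutely continuous spectrum for all $\lambda_1,\lambda_2\in(0,\lambda_0)$ and all $\omega_1,\omega_2$. The same holds for any $\lambda_1>0$ if $\lambda_2$ is small enough in terms of $\lambda_1$.
(b) For every $\lambda>0$ there is $d_0$ such that $H^{(d)}$, with all $\lambda_i=\lambda$, has purely absolutely continuous spectrum for all $d\ge d_0$ and all phases.

**Theorem 2.** For every $\lambda>0$ there is $s(\lambda)\in(0,s_\nu(\lambda))$ such that $\mu_{\lambda,\omega}$ has exact dimension $s(\lambda)$ for almost every $\omega$. Moreover $s(\lambda)\to1$ as $\lambda\to0$. For all couplings and almost all phases, the spectrum of $H^{(d)}$ is purely absolutely continuous if $\sum s(\lambda_i)>1$, and purely singular continuous if $\sum s(\lambda_i)<1$.

**Theorem 3.** For all couplings, the density of states of $H^{(d)}$ is absolutely continuous if $\sum s_\nu(\lambda_i)>1$, and singular otherwise.

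Since $s<s_\nu$, the two thresholds differ. The case $\sum s(\lambda_i)=1$ of Theorem 2 is left open.

**Method.** The key idea of [L], building on [TZ], is that a nonzero Anosov cocycle makes the temporal distance function of the trace map oscillate at every scale. We prove a version of this for all $\lambda$ (§4). We then show that each $\mu_{\lambda,\omega}$ is a Gibbs measure with matrix weights (§5). The oscillation forces the scaling ratios of its small pieces to be almost uniformly distributed (§6). This randomness replaces the averaging over couplings in [DGS] (§7). A separate argument shows that the dimensions tend to one at weak coupling, uniformly in the phase (§3).

Inequalities between symmetric matrices are meant as forms. The constants $c,C>0$ and $\theta\in(0,1)$ may change from line to line. "$C^{1+}$" means $C^1$ with Hölder derivative.

## 2. Transfer matrices and spectral measures

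In §§2–3, constants depend only on an upper bound for $\lambda$ unless indicated.

For a word $w$, let $M_w(z)$ be the transfer matrix across $w$. It acts on the data $(\psi(j),\psi(j-1))$ of a solution at the first site $j$ of $w$. The *mass* of $\psi$ on $w$ is $\sum|\psi|^2$ over the sites of $w$. At real energy $E$ it is a quadratic form $Q_w(E)$ in the data. With $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and the $SL_2(\mathbb R)$-invariant form $\kappa(v)=\operatorname{Im}(v_1\bar v_2)$, we have
$$M_w^{-1}M_w'=JQ_w,\qquad \kappa(M_w(z)v)-\kappa(v)=\operatorname{Im}z\cdot(\text{mass on }w).\tag{2.1}$$

Let $\mathsf a_n=\sigma^n\mathsf a$ and $\mathsf b_n=\sigma^n\mathsf b=\mathsf a_{n-1}$. Each $\omega$ is canonically cut into *level-$n$ blocks* $\mathsf a_n,\mathsf b_n$, and these partitions are nested. Put $A_n=M_{\mathsf a_n}$, $B_n=M_{\mathsf b_n}$ and $Q_n=Q_{\mathsf a_n}$. Then $(A_{n+1},B_{n+1})=(B_nA_n,A_n)$ and
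$$\tfrac12(\operatorname{tr}A_n,\operatorname{tr}B_n,\operatorname{tr}A_nB_n^{-1})=T^n\ell(E),$$
where $T(x,y,z)=(2xy-z,x,y)$ and $\ell(E)=(\frac{E-\lambda}2,\frac E2,1)$. These points lie on the surface
$$S_\lambda=\{x^2+y^2+z^2-2xyz=1+\lambda^2/4\}.$$
Equivalently, $\det(A_nB_n-B_nA_n)=-\lambda^2$. We use Sütő's theorem [S].

**(F1)** The spectrum $\Sigma$ of $H_{\lambda,\omega}$ is the set of $E$ for which $(T^n\ell(E))_{n\ge0}$ is bounded. On $\Sigma$ one has $|\operatorname{tr}A_n|\le2+\lambda$.

For $E\in\Sigma$ and $n\ge2$, put $D_n=(\det Q_n)^{1/2}$ and $U_n=D_n^{1/2}Q_n^{-1/2}\in SL_2(\mathbb R)$. The next two lemmas refine ideas of [DKL] and [JL].

**Lemma 2.1.** The matrices $U_n^{-1}A_nU_n$ and $U_n^{-1}B_nU_n$ are bounded. Also $Q_{n-1}\asymp Q_n$ and $Q_{n+1}\ge(1+c)Q_n$.

*Proof.* Write $A=A_n$ and $B=B_n$. By Cayley–Hamilton and (F1), a product $W$ of boundedly many factors $A^{\pm1},B^{\pm1}$ is a combination of $I,A,B,BA$ with bounded coefficients. Since $B=ABA-\operatorname{tr}(AB)A+\operatorname{tr}(B)I$, it is also such a combination of $I,A,BA,ABA$.

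These are the transfer matrices to the first four blocks of $\mathsf a_{n+3}=\mathsf a_n\mathsf b_n\mathsf a_n\mathsf a_n\mathsf b_n$, and a copy of $\mathsf a_n$ starts at each of these blocks. Hence $Q_n[Wv]\lesssim Q_{n+3}[v]$. Applying this on each of the five blocks gives $Q_{n+3}[Wv]\lesssim Q_{n+3}[v]$.

Taking $W=A_{n+3},B_{n+3}$ proves the first claim from level 5 on. Compactness handles the lower levels. The other claims follow from $Q_{n+1}=Q_n+A_n^TQ_{n-1}A_n$. ∎

Let $w$ be a prefix of $\mathsf a_n$, and write $Q_w=\sum\phi_j\phi_j^T$ with one term per site. Then $M_w(E)^{-1}M_w(z)$ is the ordered product of the matrices $I+(z-E)J\phi_j\phi_j^T$. Since $\sum|U_n^T\phi_j|^2\le2D_n$,
$$\|U_n^{-1}M_w(E)^{-1}M_w(E+\zeta/D_n)U_n-I\|\le e^{2|\zeta|}-1.\tag{2.2}$$

Let $Z_n$ be the transfer matrix from the left end of the level-$n$ block containing $0$ to the site $0$. Put $F_n=Z_n(E)U_n$. By Lemma 2.1 and (2.2), there is $c_0\in(0,1)$ with the following property. For $|\zeta|\le c_0$, the solution at energy $E+\zeta/D_n$ with data $v$ at $0$ has
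$$\text{mass}\asymp D_n|F_n^{-1}v|^2\tag{2.3}$$
on that block, and also on each of its two neighbours.

Let $\mathsf M$ be the $2\times2$ matrix spectral measure of $(\delta_0,\delta_{-1})$, so that $\mu_{\lambda,\omega}=\operatorname{tr}\mathsf M$. Let $\mathsf P(z)=\operatorname{Im}\int(t-z)^{-1}d\mathsf M(t)$ for $\operatorname{Im}z>0$. If $v_\pm$ are the data at $0$ of the solutions that are $\ell^2$ at $\pm\infty$, the usual formula for the Green function gives
$$\mathsf P=\operatorname{Im}\mathfrak g(v_+,v_-),\qquad \mathfrak g(v,v')=\frac{vv'^T+v'v^T}{2\det(v,v')}.$$
Note that $\mathfrak g(Fv,Fv')=F\mathfrak g(v,v')F^T$ when $\det F=1$.

**Lemma 2.2.** Let $E\in\Sigma$, $n'\ge n\ge2$ and $y\asymp1/D_n$. Then:

(a) $\|F_n^{-1}F_{n'}\|^2\lesssim\theta^{n'-n}D_{n'}/D_n$;

(b) $\mathsf P(E+iy)\asymp F_nF_n^T$;

(c) $\mathsf M([E-y,E+y])\asymp D_n^{-1}F_nF_n^T$.

*Proof.* (a) The level-$(n+2)$ block of $0$ contains the level-$n$ block of $0$ and one of its neighbours. So the mass in (2.3), at $\zeta=0$, grows geometrically in $n$. This gives $D_n|F_n^{-1}v|^2\lesssim\theta^{n'-n}D_{n'}|F_{n'}^{-1}v|^2$.

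(b) By Harnack's inequality we may take $y=c_0/D_n$. By (2.1) and (2.3), the vectors $\tilde v_\pm=F_n^{-1}v_\pm$ satisfy $\mp\kappa(\tilde v_\pm)\gtrsim|\tilde v_\pm|^2$. Their directions therefore lie in fixed compact subsets of the lower and upper half-planes. There $\operatorname{Im}\mathfrak g$ is continuous and positive definite.

(c) The upper bound follows from (b). For $y'=1/D_{n+k}$, comparing Poisson kernels gives
$$\mathsf P(E+iy')\le \mathsf M([E-y,E+y])/y'+2(y'/y)\mathsf P(E+iy).$$
By (a) and (b), the last term is $\lesssim\theta^k\mathsf P(E+iy')$. Absorb it by fixing $k$ large, and use $F_{n+k}F_{n+k}^T\asymp_kF_nF_n^T$. ∎

## 3. Weak coupling

For $\xi\in\mathbb R^2$, write $\mu_\xi=\xi^T\mathsf M\xi$ and $P_\xi=\xi^T\mathsf P\xi$. Let $y_0$ be a small absolute constant.

**Proposition 3.1.** For every $s<1$, the following holds for all sufficiently small $\lambda$ and all $\omega,\xi$. If an interval of length $y\le y_0$ contains $E\in\Sigma$ and is divided into intervals $I$ of length $\rho y$, then
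$$\sum_I\mu_\xi(I)^{3/2}\le C_s\,\rho^{s/2}\big(yP_\xi(E+iy)\big)^{3/2}.$$

*Proof.* We claim that there is an absolute constant $C_*$ such that, for every integer $L\ge2$ and all $\lambda<\lambda_0(L)$,
$$\int_{E-y}^{E+y}P_\xi(t+iy/L)^{3/2}dt\le C_*\,yP_\xi(E+iy)^{3/2}\qquad(E\in\Sigma,\ y\le y_0).\tag{3.1}$$

Assume this. For each $L$-adic subinterval $I$ meeting $\Sigma$, choose $E_I\in I\cap\Sigma$ and put $m(I)=|I|P_\xi(E_I+i|I|)\ge\mu_\xi(I)/2$. By (3.1) and Harnack's inequality, the children $I'$ of $I$ satisfy
$$\sum m(I')^{3/2}\le CL^{-1/2}m(I)^{3/2}$$
with $C$ absolute. Choose $L$ with $CL^{-1/2}\le L^{-s/2}$ and iterate.

To prove (3.1), take any sequence of data with $\lambda\to0$. It suffices to bound the upper limit of the ratio of the two sides by an absolute constant along a subsequence.

*The limit.* Choose $n$ with $c_0/C\le yD_n\le c_0/2$. Normalize $|F_n^T\xi|=1$, so that $P_\xi(E+iy)\asymp1$. By (2.2), we may assume that $yD_n$ converges and that
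$$U_n^{-1}A_n(E+\zeta/D_n)U_n\to A(\zeta),\qquad U_n^{-1}B_n(E+\zeta/D_n)U_n\to B(\zeta)$$
locally uniformly. The limits are entire, real on $\mathbb R$, and $O(e^{2|\zeta|})$. They satisfy
$$\det(AB-BA)=0,\qquad|\operatorname{tr}A(0)|\le2,\qquad A^{-1}A'=J(I+O(\zeta))\ \text{ near }0.$$
For $|\zeta|\le c_0$ and $\operatorname{Im}\zeta>0$, (2.1) and (2.2) give
$$\kappa(Wv)-\kappa(v)\ge c\operatorname{Im}\zeta\,|v|^2\qquad(W=A(\zeta),B(\zeta)).\tag{3.2}$$
In particular, $A(\zeta)$ has no unimodular eigenvalue for small nonreal $\zeta$.

*The limits commute.* Suppose $K=AB-BA\not\equiv0$. Then $K$ is nilpotent and $\operatorname{tr}(AK)=0$, so its image is an eigenline of $A$. Dividing $K$ by a power of $\zeta$, we get a holomorphic eigenvector of $A$ near $0$ that is real on $\mathbb R$. Its eigenvalue $\alpha$ is real on $\mathbb R$, so $\alpha(0)=\pm1$. The harmonic function $\log|\alpha|$ vanishes at $0$, is invariant under conjugation, and has no nonreal zero. This contradicts the mean value property.

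*The limit of the Weyl solutions.* Fix $\zeta$ as in (3.2). Then $A$ and $B$ have common unit eigenvectors $e_\pm$ with $\kappa(e_+)<0<\kappa(e_-)$. Both matrices contract $e_+$ and expand $e_-$.

The solution that is $\ell^2$ at $+\infty$ has $\kappa<0$ at every site. So any limit direction $v$ of $U_n^{-1}Z_n(E+\zeta/D_n)^{-1}v_+$ satisfies $\kappa(W_k\cdots W_1v)\le0$ for all $k$, for some sequence $W_j\in\{A,B\}$. This forces $v\parallel e_+$. Likewise the direction obtained from $v_-$ tends to $e_-$. Using (2.2) for $Z_n$, we conclude that
$$\limsup P_\xi(E+\zeta/D_n)\lesssim1/|\det(e_+,e_-)|.$$

*Integrability.* Let $Ae_+=\alpha e_+$. First-order perturbation theory gives
$$(\alpha'/\alpha)\det(e_+,e_-)=\det(A^{-1}A'e_+,e_-)=e_+^Te_-+O(\zeta).$$
If $\det(e_+,e_-)$ is small, then $e_-$ is close to a multiple of $e_+$. The opposite signs of $\kappa(e_\pm)$ then force $\kappa(e_+)$ to be small. Since $|e_+^Te_+|^2=1-4\kappa(e_+)^2$, the right side has modulus at least $1/2$, after decreasing $c_0$. Thus, with $x=\frac12\operatorname{tr}A$,
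$$|\det(e_+,e_-)|^{-2}\lesssim1+|\alpha'/\alpha|^2=1+\Big|\frac{x'^2}{x^2-1}\Big|\lesssim1+\Big|\frac{x'}{x-1}\Big|+\Big|\frac{x'}{x+1}\Big|.$$

The functions $x\pm1$ are bounded on $|\zeta|\le10$, and (3.2) bounds them below at $ic_0$. By Jensen's formula and the Borel–Carathéodory inequality, the last expression is $\lesssim1+\sum_j|\zeta-\zeta_j|^{-1}$ with boundedly many $\zeta_j$. Its $3/4$ power has bounded integral on every horizontal segment in the disc.

For fixed $L$, Harnack's inequality bounds the integrand in (3.1). Fatou's lemma for upper limits now gives the claim. ∎

## 4. The temporal distance function

From now on constants may depend on $\lambda$. We use two published results.

**(F2)** [Cas, DG09, Can] The set $\Lambda\subset S_\lambda$ of points with bounded full orbit is a locally maximal hyperbolic set. On it, $T$ is conjugate to a mixing subshift of finite type.

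**(F3)** [DGY] The line $\ell$ is transversal to the stable manifolds of $\Lambda$.

The map $T$ reverses the area form $dx\wedge dy/(z-xy)$. Hence the stable contraction along an orbit segment is comparable to the inverse of the unstable expansion.

### Coding

We recall the standard consequences of (F2) and (F3); see [PT, Chapter 4 and Appendix 1]. Near $\Lambda$ there are $C^{1+}$ line fields tangent to the local stable and unstable manifolds. We work in a small neighbourhood of $\Lambda$ that is a finite disjoint union of discs, and fix a fine Markov partition with one-sided shift space $X^+$.

Projecting along stable leaves to one unstable leaf per rectangle gives an embedding $\Phi:X^+\to\mathbb R$. It conjugates the shift to a $C^{1+}$ expanding map $f$. The Hölder function $\tau=\log|f'|\circ\Phi$ is cohomologous to $\tau^u=\log\|DT|_{E^u}\|$. We write $\tau_n$ for its Birkhoff sums.

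From now on, words are words of $X^+$. The word $w=w_0\dots w_n$ has length $|w|=n$, and concatenated words overlap in one letter. Let $w^*$ be an infinite continuation of $w$, chosen according to its last letter only. Put
$$r_w=e^{-\tau_{|w|}(w^*)},\qquad\text{so that}\quad r_{uv}\asymp r_ur_v,\quad C^{-|w|}\le r_w\lesssim\theta^{|w|}.$$
Let $\mathcal U(\rho)$ be the set of words with $r_w\le\rho$ that have no proper prefix with this property. Write $x\wedge x'$ for the longest common prefix and $x[j,n]$ for a subword.

The sets $T^n\ell(\Sigma)$ approach $\Lambda$ uniformly, since their limit points have bounded full orbits. By (F3), $\Sigma$ is then a finite disjoint union of compact *pieces* of the following kind. A piece is the image of a one-letter cylinder $[i_0]$ under $E(x)=h(\Phi(x))$, where $h$ is a $C^{1+}$ diffeomorphism. For a fixed large $n_0$, the point $p_n(x)=T^{n_0+n}\ell(E(x))$ lies on the local stable manifold with itinerary $x_nx_{n+1}\dots$.

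We fix a piece, write $I_u=E([u])$, and count levels from $n_0$. Thus $A_n,D_n,Z_n,\dots$ now refer to level $n_0+n$. Bounded distortion gives
$$|E(x)-E(x')|\asymp|\Phi(x)-\Phi(x')|\asymp r_{x\wedge x'},\qquad|dp_n/dE|\asymp1/r_{x[0,n]},\tag{4.1}$$
$$\operatorname{dist}(p_j(x),p_j(x'))\lesssim\begin{cases}r_{x[j,n]}&\text{if }x,x'\text{ agree on }[0,n]\ni j,\\ r_{x[n,j]}&\text{if }x,x'\text{ agree on }[n,\infty)\ni j.\end{cases}\tag{4.2}$$

### Oscillation at all scales

Let $y,y'$ be pasts and $x,x'$ futures, all sharing the letter at time $0$. The points of $\Lambda$ with itineraries $yx,yx',y'x',y'x$ are the corners of an oriented quadrilateral $R$ with stable and unstable sides. Put $\square g=g(yx)-g(yx')-g(y'x)+g(y'x')$. The temporal distance function of [L] is
$$\Delta=\sum_{j\in\mathbb Z}\square(\tau^u\circ T^j)=\sum_{j\ge1}\square(\tau\circ T^{-j}).$$

**Proposition 4.1.** There is a function $S\ge0$ on words with the following properties.

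(a) Adding $j$ letters on either side of a word changes $S$ by $O(j)$.

(b) For every $K$, every word has a right extension by $O_K(1)$ letters with $S\ge K$.

(c) Suppose $y\ne y'$ and $x\ne x'$, and let $w$ be the longest word around time $0$ common to the four itineraries. Then
$$r_w(S(w)-C)\lesssim|\Delta|\lesssim r_w(S(w)+1).$$

*Proof.* **Step 1: the curvature of the local unstable manifolds extends to a $C^{1+}$ function.**
This curvature satisfies $k(Tp)=a(p)k(p)+b(p)$. Here $a$ and $b$ are smooth functions of $p$ and the unit unstable vector $e^u(p)$, and $|a|=|\det DT|/|DTe^u|^3$. Therefore
$$k(p)=\sum_{j\ge1}a(T^{-1}p)\cdots a(T^{-j+1}p)\,b(T^{-j}p).$$
On $\Lambda$, area preservation gives $|a(T^{-1}p)\cdots a(T^{-j}p)|\,\|DT^{-j}(p)\|\lesssim\theta^j$.

Multiply $a$ and $b$ by a cutoff equal to $1$ near $\Lambda$. If its support is close enough to $\Lambda$, the last bound holds everywhere, by continuity and submultiplicativity. The $j$th term then has $C^1$ norm $O(j\theta^j)$ and $C^{1+}$ norm $O(C^j)$. By interpolation, the series converges in $C^{1+}$ with a smaller Hölder exponent. We may assume the local manifolds and the Markov partition were chosen small relative to this cutoff.

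**Step 2: Stokes' formula.**
Let $g$ be a smooth function of $p$ and $e^u(p)$. By Step 1 there is a $C^{1+}$ one-form that equals $dg$ along local unstable manifolds and vanishes along local stable manifolds. Write its differential as a Hölder function $\mathcal A_g$ times the area form. With the appropriate orientation convention, Stokes' formula gives
$$\square g=\int_R\mathcal A_g\,d\mathrm{area}.\tag{4.3}$$

Put $\mathcal A=\mathcal A_{\tau^u}$ and $S(w)=\big|\sum_{j=0}^{|w|}(-1)^j\mathcal A(T^jq_w)\big|$, where $q_w\in\Lambda$ has an itinerary beginning with $w$. Changing $q_w$ changes $S$ by $O(1)$, and (a) follows.

For (c), let $w$ occupy the times $[-m,n]$. Then $|\mathrm{area}(R)|\asymp r_w$. Since $\tau^u$ is Lipschitz, the terms of $\Delta$ with $j>n$ sum to $O(r_w)$: pair the corners lying on a common stable leaf. The same holds for $j<-m$, using unstable leaves.

For $-m\le j\le n$, the quadrilateral $T^jR$ has area $(-1)^j\mathrm{area}(R)$ and diameter $O(\theta^{n-j}+\theta^{j+m})$. Applying (4.3) to each of them gives $|\Delta|=|\mathrm{area}(R)|\,(S(w)+O(1))$. This is (c).

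For (b), it suffices to find $q\in\Lambda$ of period two with $\mathcal A(q)\ne\mathcal A(Tq)$. Indeed, if $S(w)<K$, one can then append a connecting word followed by sufficiently many periods of $q$.

**Step 3: reduction to a Birkhoff invariant.**
By Moser's theorem [M], near a point $q$ of period two there are analytic coordinates in which
$$T^2(u,s)=(u\,\mathsf m(us),\ s/\mathsf m(us)).$$
Measuring the expansion of $T^2$ with $|du|$ gives the function
$$\tilde\tau=\log|\mathsf m(us)+\mathsf m'(us)(us+lu^2)|,$$
where $l=O(s)$ is the slope of $e^u$. We have $\tau^u+\tau^u\circ T=\tilde\tau+g\circ T^2-g$ with $g$ as in Step 2.

Let $R$ shrink to $q$, with one corner at $q$ and the opposite corner at $(u,s)$. Since $\tilde\tau$ is constant on the axes,
$$\square\tilde\tau=\big(2\mathsf m'(0)/\mathsf m(0)+o(1)\big)us.$$
By (4.3), also $\square\tilde\tau=(\mathcal A(q)-\mathcal A(Tq)+o(1))\,\mathrm{area}(R)$. As $|us|\asymp|\mathrm{area}(R)|$, it remains to show that $\mathsf m'(0)\ne0$.

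**Step 4: the computation.**
Twice the coordinates along an orbit form a sequence with
$$X_{n+1}+X_{n-2}=X_nX_{n-1},\qquad X_n^2+X_{n-1}^2-X_{n+1}X_{n-2}=4+\lambda^2.\tag{4.4}$$
Subtracting two consecutive instances of the recurrence gives
$$X_{n+2}-X_{n-2}=(X_n+1)(X_{n+1}-X_{n-1}).\tag{4.5}$$
Let $M>4$ solve $M^2-3M=4+\lambda^2$, and let $P,Q>0$ satisfy $P+Q=PQ=M$. The sequence $P,Q,P,Q,\dots$ defines our point $q$.

Put $t^2=\mathsf m(\epsilon^2)$ and $\gamma=t+1/t$. The orbit of $(u,s)=(\epsilon z,\epsilon/z)$ has expansions
$$X_n=\sum_j\alpha_j(zt^n)^j\quad(n\text{ even}),\qquad X_n=\sum_j\beta_j(zt^n)^j\quad(n\text{ odd}).$$
Here $\alpha_j,\beta_j=O(\epsilon^{|j|})$, $\alpha_0=P+O(\epsilon^2)$ and $\beta_0=Q+O(\epsilon^2)$.

To first order, (4.5) gives $\gamma\alpha_{\pm1}=(P+1)\beta_{\pm1}$ and $\gamma\beta_{\pm1}=(Q+1)\alpha_{\pm1}$. So these four coefficients are all nonzero to first order, and $\gamma^2=2M+1$ at $\epsilon=0$. Rescaling $u$ and $s$, we may assume $\alpha_{-1}=\alpha_1$ and $\beta_{-1}=\beta_1$ up to $O(\epsilon^3)$.

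Put $e=\alpha_1\beta_1/\gamma$, so that $|e|\asymp\epsilon^2$. All identities below hold modulo $O(\epsilon^4)$. We have $\alpha_1^2=(P+1)e$ and $\beta_1^2=(Q+1)e$. The coefficient of $z^2$ in (4.5) gives
$$(2M-1)\alpha_2-(P+1)\beta_2=e=(2M-1)\beta_2-(Q+1)\alpha_2.$$
Hence
$$\alpha_2=\frac{(2M+P)e}{2M(2M-3)},\qquad\beta_2=\frac{(2M+Q)e}{2M(2M-3)}.$$
The constant terms in (4.4) give
$$\alpha_0+\beta_0-\alpha_0\beta_0=(2M+1)e,\qquad(\alpha_0+\beta_0)^2-3\alpha_0\beta_0=M^2-3M+(4M^2-4M-6)e.$$
Solving these,
$$(\alpha_0+1)(\beta_0+1)=2M+1+\frac{4M^2-16M-15}{2M-3}\,e.$$

The coefficient of $z$ in (4.5) gives $\gamma(1-\beta_2)\alpha_1/\beta_1=\alpha_0+1-\alpha_2$, and the same equation with $\alpha$ and $\beta$ exchanged. Multiplying the two,
$$\gamma^2=(\alpha_0+1)(\beta_0+1)+(M+P)\alpha_2+(M+Q)\beta_2.$$
The last two terms sum to $(4M-1)e/(2M-3)$. Therefore
$$\gamma^2=2M+1+\frac{4(M^2-3M-4)}{2M-3}\,e=2M+1+\frac{4\lambda^2}{2M-3}\,e.$$
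Since $\gamma^2=\mathsf m(\epsilon^2)+\mathsf m(\epsilon^2)^{-1}+2$, we get $\mathsf m'(0)\ne0$ for every $\lambda>0$. ∎

## 5. The matrix Gibbs property

**Proposition 5.1.** For each piece and each $\omega$ there are real matrices $G_n(x)$, bounded together with their inverses, whose products $G_{n,n'}=G_n\cdots G_{n'-1}$ satisfy the following, uniformly in $\omega$.

- **(G1)** $\mathsf M(I_u)\asymp G_{0,n}(x)G_{0,n}(x)^T$ for $|u|=n$ and $x\in[u]$.
- **(G2)** $\|G_{n,n'}\|\lesssim\theta^{n'-n}$.
- **(G3)** $G_{n,n'}(x)^{-1}G_{n,n'}(x')=I+O(\theta^k)$ if $x,x'$ agree on $[0,n'+k]$.
- **(G4)** $G_{n,n'}(x')G_{n,n'}(x)^{-1}=I+O(\theta^k)$ if $x,x'$ agree on $[n-k,\infty)$.

The same holds with $\nu_\lambda I$ in place of $\mathsf M$ and $G_n=\varphi^{-1/2}I$.

*Proof.* **Normal form.** Let $(A,B)$ be a real pair with trace coordinates $p=(x,y,z)\in S_\lambda$. Conjugate it so that $AB-BA=\operatorname{diag}(\lambda,-\lambda)$. Then
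$$A=\begin{pmatrix}x&\alpha\\\alpha'&x\end{pmatrix},\quad B=\begin{pmatrix}y&\beta\\\beta'&y\end{pmatrix},\quad\binom\alpha\beta(\alpha'\ \ \beta')=\begin{pmatrix}x^2-1&xy-z+\frac\lambda2\\xy-z-\frac\lambda2&y^2-1\end{pmatrix}.$$
A diagonal conjugation makes $\alpha^2+\beta^2=1$. The off-diagonal entries are then determined by $p$ up to a common sign. This gives a smooth normal form $(\mathsf A(p),\mathsf B(p))$ near $\Lambda$. It also gives a smooth $\Gamma(p)$, with $|\det\Gamma|=1$, such that
$$(\mathsf{BA},\mathsf A)(p)=\Gamma(p)\,(\mathsf A,\mathsf B)(Tp)\,\Gamma(p)^{-1}.$$

Thus $(A_n,B_n)=C_n(\mathsf A,\mathsf B)(p_n)C_n^{-1}$, with $|\det C_n|=1$ and $C_{n+1}=C_n\Gamma(p_n)$. Since $\alpha\beta'-\alpha'\beta=\lambda$, a bounded pair is brought to normal form by a bounded conjugation. By Lemma 2.1, $U_n^{-1}C_n$ is bounded.

**The two scales agree: $D_n\asymp1/r_{x[0,n]}$.** By (4.1) we must show $D_n\asymp|p_n'|$, where $'=d/dE$. The bound $|p_n'|\lesssim D_n$ follows from (2.1).

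Conversely, $C_n^{-1}C_n'$ is traceless. Differentiating the conjugacy and using (2.1) therefore gives a symmetric matrix $Y$ with
$$C_n^TQ_nC_n=\mathsf A^TY\mathsf A-Y+O(|p_n'|),\qquad C_n^TQ_{n-1}C_n=\mathsf B^TY\mathsf B-Y+O(|p_n'|).$$
Both left sides are $\gtrsim D_nI$. If $|p_n'|/D_n$ were too small, the Hermitian form $Y$ would satisfy $Y[Wv]\ge Y[v]+c'|v|^2$ for $W=\mathsf A,\mathsf B$, with $c'>0$.

Take any product of such matrices and an eigenvector $v$ with eigenvalue of modulus at least one. Then $Y[v]>0$, and each factor multiplies the value of $Y$ by at least $1+c'/\|Y\|$. Hence $|\operatorname{tr}A_{n+k}|\to\infty$ as $k\to\infty$, contradicting (F1).

**The cocycle.** Define the *digit* $\varepsilon_n(\omega)$ to be $1$ if the level-$n$ block of $0$ is $\mathsf b_n$, and $0$ otherwise. Then $Z_{n+1}=Z_nA_n^{\varepsilon_n}$. Put
$$\Gamma_0=Z_1C_1,\qquad\Gamma_n=\mathsf A(p_n)^{\varepsilon_n}\Gamma(p_n)\ \ (n\ge1),\qquad G_n=e^{-\tau(x_nx_{n+1}\dots)/2}\,\Gamma_n.$$
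Then $\Gamma_{0,n}=Z_nC_n$ for $n\ge1$. So (G1) follows from Lemma 2.2(c) and (4.1). Lemma 2.2(a) gives
$$r_{x[n,n']}\|\Gamma_{n,n'}(x)\|^2\lesssim\theta^{n'-n},\tag{5.1}$$
which is (G2).

For (G4), put $H_j=\Gamma_{n,j}(x')\Gamma_{n,j}(x)^{-1}$. By (4.2) and (5.1),
$$H_j^{-1}H_{j+1}=\Gamma_{n,j}(x)\,\Gamma_j(x')\Gamma_j(x)^{-1}\,\Gamma_{n,j}(x)^{-1}=I+O(\theta^k\theta^{j-n}).$$
Multiplying over $j$ proves (G4). The same telescoping from the right end proves (G3), since $\tau$ is Hölder.

**The density of states.** Let $|u|=n$. Shift $\omega$ so that a given level-$n$ block starts at $0$. Lemma 2.2(c) gives $\mathsf M(I_u)\asymp Q_n(E)^{-1}$ for every $E\in I_u$. Hence the spectral measures of the sites of the block give $I_u$ total mass
$$\int_{I_u}\operatorname{tr}(Q_{\rm block}\,d\mathsf M)\asymp1.$$
Blocks have length $\asymp\varphi^n$, so the ergodic theorem gives $\nu_\lambda(I_u)\asymp\varphi^{-n}$. ∎

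In either case define $w_n(v)=\|G_{n,n+|v|}(x)\|^2$, where $x[n,n+|v|]=v$. If no such $x$ exists, put $w_n(v)=0$. By (G3) and (G4), the choice of $x$ matters only up to a bounded factor. We have
$$C^{-|v'|}w_n(v)\lesssim w_n(vv')\lesssim w_n(v)\,w_{n+|v|}(v'),\qquad w_n(v)\lesssim\theta^{|v|},\tag{5.2}$$
$$\sum_{|v'|=k}w_n(vv')\asymp w_n(v),\qquad\sum_{|v|=k}w_n(v)\asymp1.\tag{5.3}$$
To prove (5.3), fix $x\in[uv]$ with $|u|=n$, and apply (G1) to $\mathsf M(I_{uv})=\sum_{v'}\mathsf M(I_{uvv'})$. Multiply by $G_{0,n}(x)^{-1}$ on the left and by its transpose on the right. Then use (G3) and take traces.

## 6. Distribution of the scaling ratios

The next lemma is an induction on scales in the manner of Dolgopyat and of Dyatlov–Jin [DJ]. For words $x,y$ of length $L$, with $y$ ending in the first letter of $x$, put $K(x,y)=e^{ib\tau_L(yx^*)}$. Otherwise put $K(x,y)=0$.

**Lemma 6.1.** For every $\eta>0$ there is $b_0$ such that, for $b_0\le|b|\le e^{\sqrt L}$ and $n\ge L$, the operator
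$$\mathcal Kg(x)=\sum_yK(x,y)g(y)w_{n-L}(y)$$
has norm at most $\eta$ from $\ell^2(w_{n-L})$ to $\ell^2(w_n)$.

*Proof.* We may fix the common letter of $x$ and $y$. Averages over $x$ and $y$ use the weights $w_n$ and $w_{n-L}$. We choose $\epsilon$, then $k$, then $l$, then $b_0$, and $o(1)$ refers to $b_0\to\infty$. Extending the words arbitrarily to infinite ones, we have
$$K(x,y)\overline{K(x',y)}\,\overline{K(x,y')}K(x',y')=e^{ib\Delta}+O(|b|\theta^L)=e^{ib\Delta}+o(1).\tag{6.1}$$

*Good suffixes.* Let $J_v$ be the set of $y$ with suffix $v$. Call $v$ *good* if $J_v$ has weight at least $\epsilon w_{n-|v|}(v)$. By (5.3), the bad suffixes of a given length carry total weight $O(\epsilon)$.

By (5.2) and (5.3), $J_{v'v}$ has weight $O(\theta^{|v'|}w_{n-|v|}(v))$. So if $v$ is good, two independent elements of $J_v$ differ within $l_0=l_0(\epsilon)$ further letters with probability at least $1/2$.

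*One scale.* Fix $v$ with $|v|\le kl$. Partition the words $x$ by their shortest prefix $u$ such that
$$|b|\,r_{vu}(1+S(vu))\le\delta_0.$$
For large $b_0$ the left side is $\asymp\delta_0$, and $|u|=O(\sqrt L)$. Fix $\delta_0$ small. Proposition 4.1(a,c) then shows that for $x,x'\in[u]$:

1. $|b\Delta|\le1$ if $y,y'\in J_v$;
2. $|b\Delta|\lesssim(1+l)\theta^l$ if $y,y'\in J_{v'v}$ with $|v'|=l$.

Suppose $v$ is good. By Proposition 4.1(a,b), we can extend $u$ by $O_\epsilon(1)$ letters to a word $\tilde u$ that has two successors and for which $S(v\tilde u)$ is as large as we like compared with $l_0$. By (5.2) and (5.3), the following event has probability at least $c(\epsilon)$: the words $x,x'$ take these two branches, and $y,y'$ differ within $l_0$ letters. On this event Proposition 4.1(c) gives $|b\Delta|\ge c(\epsilon)$.

Consider $K$ on $[u]\times J_v$ with normalized measures. The fourth power of its operator norm is at most the average of (6.1), hence at most $1-c(\epsilon)$. So its squared norm is at most $\gamma_v$, where $\gamma_v=\gamma(\epsilon)<1$ for good $v$, and $\gamma_v=1$ for bad $v$.

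*Recursion.* Let $g_v(x)$ be the average of $K(x,y)g(y)$ over $y\in J_v$. Let $e(v)$ be the average of $|g_v|^2$ over all $x$, and let $\|g\|_v^2$ be the average of $|g|^2$ over $J_v$. By item 2 and (6.1), for $x\in[u]$,
$$g_v(x)=\operatorname*{avg}_{x'\in[u]}\ \operatorname*{avg}_{y'\in J_v}K(x,y')\overline{K(x',y')}\,g_{v'v}(x')+O(\theta^{l/2}\|g\|_v).$$
Here $v'$ is the word of length $l$ with $y'\in J_{v'v}$. Apply the norm bound for each $x'$ and sum over $u$. This gives
$$e(v)\le\gamma_v\operatorname*{avg}_{y'\in J_v}e(v'v)+O(\theta^{l/2}\|g\|_v^2).$$

Iterate $k$ times from the suffix of length $0$, and finish with $e(v)\le\|g\|_v^2$. We get
$$\|\mathcal Kg\|^2\lesssim(\gamma^{k/2}+k\theta^{l/2})\|g\|^2,$$
provided $g$ is supported on words for which at least half of the suffixes of lengths $0,l,\dots,(k-1)l$ are good.

By Markov's inequality, the remaining words have weight $O(\epsilon)$. By Cauchy–Schwarz they contribute $O(\sqrt\epsilon)$ to the norm. Choosing the parameters in the stated order finishes the proof. ∎

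For a large integer $N$, put
$$L=\lfloor\sqrt N\rfloor,\qquad B=2^{\lfloor N^{1/5}\rfloor}.$$

**Lemma 6.2.** Let $n\asymp N$ and $x\in X^+$. For words $u$ of length $n$ from $i_0$ to $x_0$, put $Y(u)=\tau_n(ux)-\log|h'(\Phi(ux))|$. For every $\epsilon>0$ and every interval $\mathcal I$ of length $B^{-2}$,
$$\sum_{Y(u)\in\mathcal I}w_0(u)\lesssim_\epsilon B^{\epsilon-2}.$$

*Proof.* Fix a small $\eta$ and put $k=1+\lceil2\log B/\log(1/\eta)\rceil$, so that $kL=o(N)$. Write $u=u_0u_1\cdots u_k$ with $|u_j|=L$ for $j\ge1$. By (5.2), $w_0(u)$ is at most $C^k$ times the product of the weights of the $u_j$. With $u_0$ fixed,
$$Y(u)=Y_1(u_1)+\sum_{j=1}^{k-1}\tau_L(u_ju_{j+1}^*)+Y_2(u_k)+O(k\theta^L)$$
for some functions $Y_1,Y_2$. The error is $o(B^{-2})$.

Consider the distribution of the main term under the product weights on admissible $u_1,\dots,u_k$. Its Fourier transform is always $O(C^k)$. By Lemma 6.1 it is $O(\eta^{k-1})$ for $b_0\le|b|\le B^2$. Esseen's concentration inequality, followed by summation over $u_0$, bounds the sum in the lemma by
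$$C^kB^{-2}\big(b_0C^k+B^2\eta^{k-1}\big)\lesssim_\eta C^{2k}B^{-2}.$$
The constant $C$ does not depend on $\eta$. So $C^{2k}\lesssim B^\epsilon$ once $\eta$ is small. ∎

## 7. A criterion for absolute continuity

We say that the weights satisfy $(D_s)$ if there is $\delta>0$ such that, for all $n$ and all dyadic $\rho\le1$,
$$\sum\{w_n(v):\ v\in\mathcal U(\rho),\ w_n(v)>\rho^s\}\lesssim(1+n)^2\rho^\delta.$$

**Proposition 7.1.** For $i=1,\dots,d$, take the restriction of some $\mu_{\lambda_i,\omega_i}$ or $\nu_{\lambda_i}$ to a piece, and suppose its weights satisfy $(D_{s_i})$. If $\sum s_i>1$, the convolution of these measures is absolutely continuous.

The proof combines $L^1$ Littlewood–Paley estimates, as in [ARW, P], with Kaufman's averaging over dilations.

*Proof.* **Discrete models.** For each factor put
$$m_K=\sum_{|u|=K}\|G_{0,K}(u^*)\|_{HS}^2\,\delta_{E(u^*)}.$$
By (G1) and (5.3), any weak limit of $m_K$ is comparable to the given measure on all cylinders, and hence equivalent to it.

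Let $\chi$ be a Schwartz function whose Fourier transform is supported in $\frac12\le|\xi|\le2$ and generates a dyadic partition of unity. Put $\chi_R(t)=R\chi(Rt)$. We will show that, for large $N$ and all $K$ sufficiently large in terms of $N$,
$$\|\chi_{2^N}*m_K^{(1)}*\dots*m_K^{(d)}\|_{L^1}\lesssim N^CB^{-c}.\tag{7.1}$$
This bound passes to weak limits and is summable in $N$, so it proves the proposition.

**Decomposing one factor.** Put $\rho=B2^{-N}$. Write each word of $\mathcal U(\rho)$ starting with $i_0$ as $uv$, where $v=v'v''$ and $|v'|=|v''|=L$. Its length $n$ is $\asymp N$. Put $\Phi_v(x)=(\Phi(vx)-\Phi(v^*))/r_v$. Bounded distortion gives
$$E(uvx)=E(uv^*)+\rho\,t_{uv}\Phi_v(x)+O(\rho\theta^L),\qquad|t_{uv}|=(r_v/\rho)e^{-Y(u)}\asymp1,\tag{7.2}$$
where $Y$ is the function of Lemma 6.2 for the point $v^*$.

For each pair $(n,v)$ fix one admissible prefix $u^\circ$. By (G3) and (G4),
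$$G_{0,K}(uvx)=V_{uv}\,(I+O(\theta^L))\,W(x),\qquad V_{uv}=G_{0,n-L}(uv^*),\quad W(x)=G_{n-L,K}(u^\circ vx).$$
The matrix $W(x)$ does not depend on $u$, and
$$\|G_{0,K}(uvx)\|_{HS}^2=\sum_{j,j'}(V^TV)_{jj'}(WW^T)_{jj'}+O(\theta^L\|V\|^2\|W\|^2).\tag{7.3}$$

For $\gamma=(n,v,j,j')$ define the signed measure
$$\beta_\gamma=\frac1{w_{n-L}(v'')}\sum_{|y|=K-n}\big(W(y^*)W(y^*)^T\big)_{jj'}\,\delta_{\Phi_v(y^*)}.$$
By (5.2) and (5.3), the atoms for which $y$ has prefix $y_1$ have total variation $O(w_n(y_1))$. Delete those for which $y_1\in\mathcal U(1/B)$ and $w_n(y_1)>B^{-s}$, and keep the name $\beta_\gamma$. By $(D_s)$, this removes total variation $O(N^2B^{-\delta})$.

Now $\beta_\gamma$ has bounded support and bounded total variation. By (4.1), its variation on each interval of length $1/B$ is $O(B^{-s})$. Smoothing at that scale and applying Plancherel gives
$$\int_{|\xi|\le CB}|\hat\beta_\gamma(\xi)|^2d\xi\lesssim B^{1-s}.\tag{7.4}$$

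Write $t\cdot\beta$ for the image of $\beta$ under dilation by $t$. By (7.2) and (7.3), $m_K$ is approximated by a linear combination of translates of the measures $(\rho t_{uv})\cdot\beta_\gamma$. The coefficients are $O(w_0(u)\,\pi_\gamma)$, where
$$\pi_\gamma=w_{n-2L}(v')\,w_{n-L}(v''),\qquad\sum_\gamma\pi_\gamma\lesssim N.$$

The approximation alters $m_K$ by $O(N\theta^L+N^3B^{-\delta})$ in total variation, and moves atoms by $O(2^{-N}B\theta^L)$. Making it in every factor therefore changes the left side of (7.1) by $O(N^CB^{-c})$.

**Averaging.** Fix $\gamma_1,\dots,\gamma_d$ and put
$$\Psi(t_1,\dots,t_d)=\|\chi_B*(t_1\cdot\beta_{\gamma_1})*\dots*(t_d\cdot\beta_{\gamma_d})\|_{L^1}.$$
By the triangle inequality and rescaling by $\rho$, it remains to bound
$$\sum_{u_1,\dots,u_d}\ \prod_iw_0^{(i)}(u_i)\ \Psi(t_{u_1v_1},\dots,t_{u_dv_d}).$$
The function $\Psi$ is $O(B)$-Lipschitz. By Lemma 6.2, the sum is therefore
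$$\lesssim_\epsilon B^{d\epsilon}\Big(B^{-1}+\int_{|t_i|\asymp1}\Psi\,dt\Big).$$

Since the supports are bounded, $\Psi$ is at most a constant times the corresponding $L^2$ norm, plus $O(B^{-1})$. By Plancherel and (7.4), the integral in $t$ of the squared $L^2$ norm is
$$\lesssim\int_{|\xi|\asymp B}\prod_i\Big(\int_{|t|\asymp1}|\hat\beta_{\gamma_i}(t\xi)|^2dt\Big)d\xi\lesssim B^{1-\sum s_i}.$$
Taking $\epsilon$ small proves (7.1). ∎

## 8. Proofs of the theorems

### Proof of Theorem 1

By (5.2), $w_n(v)\lesssim r_v^{2s_0}$ for some $s_0=s_0(\lambda)>0$. So $(D_{s_0})$ holds for every $\omega$. Proposition 7.1, applied to all choices of pieces, gives (b) for $d>1/s_0$.

Now let $s<1$, and let $\lambda$ be as small as Proposition 3.1 requires. Fix $u$ of length $n$ and $x\in[u]$. Let $\xi_1,\xi_2$ be the rows of $G_{0,n}(x)^{-1}$. By (G1), (G3) and Lemma 2.2,
$$w_n(v)\asymp\sum_j\mu_{\xi_j}(I_{uv}),\qquad r_uP_{\xi_j}(E+ir_u)\asymp1\quad(E\in I_u).$$
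For $v\in\mathcal U(\rho)$, the sets $I_{uv}$ are disjoint and have diameter $O(\rho r_u)$. Cover $I_u$ by boundedly many intervals of length $\asymp r_u$ and at most $y_0$, and apply Proposition 3.1 to each. Using one $u$ for each final letter, we get
$$\sum_{v\in\mathcal U(\rho)}w_n(v)^{3/2}\lesssim\rho^{s/2}.$$

By Chebyshev's inequality, $(D_{s'})$ holds for all $s'<s$ and all $\omega$. Taking $s'>1/2$ in both factors proves the first statement of (a). Taking $s'>1-s_0(\lambda_1)$ in the second factor proves the second. ∎

### Proof of Theorem 2

**A stationary model.** The digit sequences $(\varepsilon_n)$ lie in the subshift with no two consecutive ones. A string $\varepsilon_n\dots\varepsilon_{n+k}$ determines the type of the level-$(n+k)$ block of $0$ and the position of the level-$n$ block inside it. So each admissible string has probability $\asymp\varphi^{-k}$.

The telescoping proof of (G4) uses only that the two orbits share a local stable manifold and the same digits. Hence, up to bounded factors, $w_n(v)$ depends only on the joint word $\mathbf v=(\varepsilon_n\dots\varepsilon_{n+|v|},v)$. Call it $w(\mathbf v)$, and put $\mathcal W(\mathbf v)=\varphi^{-|\mathbf v|}w(\mathbf v)$. Then
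$$\mathcal W(\mathbf{uv})\lesssim\mathcal W(\mathbf u)\mathcal W(\mathbf v),\qquad\sum_{|\mathbf v|=k}\mathcal W(\mathbf v)\asymp1.$$

Moreover, any $\mathbf u,\mathbf v$ can be joined by a word $\mathbf c$ of bounded length with $\mathcal W(\mathbf{ucv})\gtrsim\mathcal W(\mathbf u)\mathcal W(\mathbf v)$. To see this, fix a sufficiently long connecting word in $X^+$ and a level $m$ in its interior. Choose the digits so that the level-$m$ block of $0$ is one of the first four blocks of an $\mathsf a_{m+3}$, with the other free digits zero.

The four choices insert $I$, $\mathsf A$, $\mathsf{BA}$ or $\mathsf{ABA}$ into an otherwise identical product. By the normal form and compactness, these matrices span all $2\times2$ matrices with uniformly bounded coefficients. So one of the four choices works.

By Feng's theorem [F, Theorem 5.5], a function with these three properties has an ergodic invariant probability measure $\mathbb Q$ with $\mathbb Q[\mathbf v]\asymp\mathcal W(\mathbf v)$.

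**Dimension.** By (G1), the law of digits and itinerary under $d\mu_{\lambda,\omega}\,d\omega$ is absolutely continuous with respect to $\mathbb Q$ on each piece. The Shannon–McMillan–Breiman and Birkhoff theorems, together with (4.1), show that almost every $\mu_{\lambda,\omega}$ has exact dimension
$$s(\lambda)=\frac{\operatorname{ent}(\mathbb Q)-\log\varphi}{\bar\tau},\qquad\bar\tau=\int\tau\,d\mathbb Q.$$
By Borel–Cantelli, $(D_s)$ with $n=0$ forces $s(\lambda)\ge s$. The proof of Theorem 1 thus gives $s(\lambda)>0$, and $s(\lambda)\to1$ as $\lambda\to0$.

Since $\nu_\lambda(I_u)\asymp\varphi^{-|u|}$, the shift $X^+$ has entropy $\log\varphi$, and $s_\nu(\lambda)=\log\varphi/\bar\tau$. Thus $s\le s_\nu$. Equality would make $\mathbb Q$ the measure of maximal entropy, so that $w(\mathbf v)\asymp\varphi^{-|\mathbf v|}$ for all words.

This fails for zero digits along the period-six orbit of $(0,0,\sqrt{1+\lambda^2/4})$. There $A^2=B^2=-I$, and $(A,B)$ returns to itself after six steps, so $w(\mathbf v)\asymp r_v$. But direct differentiation shows that $DT^6$ has trace $(4+\lambda^2)^2+2>\varphi^6+\varphi^{-6}$ on $S_\lambda$. Hence $s<s_\nu$.

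**Condition $(D_s)$.** Fix $s<s(\lambda)$ and put $g(\mathbf v)=\log(w(\mathbf v)r_v^{-s})$. Along $\mathbb Q$-almost every sequence, $g/|\mathbf v|$ converges boundedly to a constant $-\gamma<0$. The sums
$$z_k(\eta)=\sum_{|\mathbf v|=k}\mathcal W(\mathbf v)e^{\eta g(\mathbf v)}$$
satisfy $z_{k+k'}\le C_1z_kz_{k'}$, uniformly in $0<\eta\le1$. By bounded convergence, $\limsup_kz_k(K/k)\lesssim e^{-K\gamma}$ for every $K$.

Choose $K$, and then $k$, so that $C_1z_k(\eta)<1$ for $\eta=K/k$. Then $z_j(\eta)$ decays exponentially in $j$. By Chebyshev's inequality, the left side of $(D_s)$ has $\omega$-average $O(\rho^{2\delta})$ for some $\delta>0$, uniformly in $n$. Multiply it by $(1+n)^{-2}\rho^{-\delta}$ and sum over $n$ and dyadic $\rho$. The result is finite almost surely, so $(D_s)$ holds for almost every $\omega$.

Proposition 7.1 now gives absolute continuity when $\sum s(\lambda_i)>1$. If $\sum s(\lambda_i)<1$, the product of the spectral measures is carried by a set of Hausdorff dimension less than one. The same is then true of their convolution, which has no atoms. ∎

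### Proof of Theorem 3

On each piece, $\nu_\lambda$ is comparable to the measure of maximal entropy of $X^+$. The preceding argument, without digits, gives $(D_s)$ for all $s<s_\nu(\lambda)$. This settles the cases $\sum s_\nu(\lambda_i)\ne1$ as before.

Suppose $\sum s_\nu(\lambda_i)=1$. The $\nu_{\lambda_i}$-measure of the ball of radius $r$ about $E(x)$ is $\asymp\varphi^{-n_i(r)}$, where $n_i(r)$ is the length of the prefix of $x$ in $\mathcal U(r)$. Since $\Delta\not\equiv0$, the function $\tau$ is not cohomologous to a constant. By the central limit theorem for Birkhoff sums,
$$\frac{\log(1/r)-\log\varphi\sum_in_i(r)}{\sqrt{\log(1/r)}}$$
converges in law to a nondegenerate centred Gaussian under the product of the measures of maximal entropy.

So the numerator has upper limit $+\infty$ with probability at least $1/2$. This is a tail event for a mixing Markov chain, so it has probability one.

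Hence $\nu_{\lambda_1}\times\dots\times\nu_{\lambda_d}$ has infinite upper one-dimensional density almost everywhere. By the standard density theorem, it is carried by a set of zero length. The image of that set under addition of coordinates is Lebesgue null and carries the convolution. ∎

## References

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Absolutely continuous convolutions and projections of fractal measures*, arXiv:2609.36035.

[Can] S. Cantat, *Bers and Hénon, Painlevé and Schrödinger*, Duke Math. J. 149 (2009).

[Cas] M. Casdagli, *Symbolic dynamics for the renormalization map of a quasiperiodic Schrödinger equation*, Comm. Math. Phys. 107 (1986).

[DEGT] D. Damanik, M. Embree, A. Gorodetski, S. Tcheremchantsev, *The fractal dimension of the spectrum of the Fibonacci Hamiltonian*, Comm. Math. Phys. 280 (2008).

[DG09] D. Damanik, A. Gorodetski, *Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian*, Nonlinearity 22 (2009).

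[DG11] D. Damanik, A. Gorodetski, *Spectral and quantum dynamical properties of the weakly coupled Fibonacci Hamiltonian*, Comm. Math. Phys. 305 (2011).

[DG18] D. Damanik, A. Gorodetski, *Spectral transitions for the square Fibonacci Hamiltonian*, J. Spectr. Theory 8 (2018).

[DGS] D. Damanik, A. Gorodetski, B. Solomyak, *Absolutely continuous convolutions of singular measures and an application to the square Fibonacci Hamiltonian*, Duke Math. J. 164 (2015).

[DGY] D. Damanik, A. Gorodetski, W. Yessen, *The Fibonacci Hamiltonian*, Invent. Math. 206 (2016).

[DJ] S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, Anal. PDE 11 (2018).

[DKL] D. Damanik, R. Killip, D. Lenz, *Uniform spectral properties of one-dimensional quasicrystals, III*, Comm. Math. Phys. 212 (2000).

[EL] S. Even-Dar Mandel, R. Lifshitz, *Electronic energy spectra of square and cubic Fibonacci quasicrystals*, Phil. Mag. 88 (2008).

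[F] D.-J. Feng, *Equilibrium states for factor maps between subshifts*, Adv. Math. 226 (2011).

[JL] S. Jitomirskaya, Y. Last, *Power-law subordinacy and singular spectra I*, Acta Math. 183 (1999).

[L] G. Leclerc, *Fourier decay of equilibrium states and the Fibonacci Hamiltonian*, arXiv:2507.23731.

[M] J. Moser, *The analytic invariants of an area-preserving mapping near a hyperbolic fixed point*, Comm. Pure Appl. Math. 9 (1956).

[P] *Absolute continuity of projections and dimension conservation for self-similar sets and measures*, arXiv:2609.29301.

[PT] J. Palis, F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations*, Cambridge University Press, 1993.

[S] A. Sütő, *The spectrum of a quasiperiodic Schrödinger operator*, Comm. Math. Phys. 111 (1987).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
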